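\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\title{Rational curves and irrational nef classes\\ on Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every Calabi--Yau threefold of Picard number at least five
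contains a rational curve. This lowers the bound of fourteen due to
Heath-Brown and Wilson. In every dimension at least three, Picard number
three suffices if the top intersection form is irreducible over $\Q$.
In that case big classes are dense in the boundary of the nef cone.
The proof replaces an irrational nef class by auxiliary line bundles
just outside the cone, which we find using the dynamics behind the
Oppenheim conjecture.
\end{abstract}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A long-standing conjecture predicts that every Calabi--Yau threefold
contains a rational curve. Wilson \cite{W89} proved this for Picard
number $\rho>19$, and Heath-Brown and Wilson \cite{HBW} for $\rho>13$.
For smaller $\rho$, the known results assume that some nonzero effective
or nef divisor fails to be ample \cite{Pet,Og,DF,LS}. The difficulty is
that the boundary of the nef cone might contain no rational class.

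This paper works directly with the irrational classes on that boundary.
We first show, in any dimension, that they lead to a birational
contraction when the intersection form is irreducible. We then analyze
reducible cubic forms and settle the conjecture for $\rho\geq5$.
The approach has parallels with the treatment of irrational K\"ahler classes by
Li, Wang and Zheng \cite{LWZ}.

Throughout, $X$ is a smooth complex projective variety such that
\begin{equation}\label{eq:setting}
 n\coloneqq\dim X\geq3,\qquad K_X\equiv0,\qquad
 X\text{ is not an \'etale quotient of an abelian variety}.
\end{equation}
We call $X$ a \emph{Calabi--Yau threefold} if, in addition, $n=3$ and
$X$ is simply connected. Let $N$ be the lattice of line bundles modulo
numerical equivalence and let $\rho$ be its rank. On $N_\R$ we consider
the rational polynomials
\[
 \mu(y)\coloneqq y^n,\qquad c(y)\coloneqq c_2(X)\cdot y^{n-2}.
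\]

\begin{theorem}[Nef boundary, contractions and rational curves]
\label{thm:main}
Let $X$ satisfy \eqref{eq:setting} and suppose that $\rho\geq3$.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item \textbf{\upshape The nef boundary.}
If $\mu$ is irreducible over $\Q$, then the big classes are dense in the
boundary of the nef cone.
\item \textbf{\upshape Contractions.}
If $\mu$ is irreducible over $\Q$, then $X$ has a nontrivial birational
contraction and contains a rational curve.
\item \textbf{\upshape Threefolds.}
Every Calabi--Yau threefold with $\rho\geq5$ contains a rational curve.
The same holds for $\rho=3,4$, unless $\mu=\ell q$, where $\ell$ is a
rational linear form and $q$ is an indefinite rational quadratic form
with no nontrivial rational zero.
\end{enumerate}
\end{theorem}

Parts~(1) and~(2) assume neither a fibration nor a rational boundary
point, and they use no form of the abundance conjecture.
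Part~(3) does not prove the full conjecture. It leaves open
$\rho\leq2$ and the stated cubic forms for $\rho=3,4$.
Remark~\ref{rem:limits} explains why the method stops there.

The arithmetic part of the proof is the following statement.

\begin{theorem}[Small values of an irreducible form]\label{thm:small}
Let $F$ be a form of degree $n\geq3$ in $\rho\geq3$ variables, with
rational coefficients and irreducible over $\Q$. Assume that $F$ is not
invariant under translation by any nonzero rational vector. Let
$x\in\R^\rho$ satisfy $F(x)=0$ and $dF_x\neq0$, and let $\mathcal C$ be
an open cone containing $x$. Then for every $\varepsilon>0$ there are
infinitely many $B\in\mathcal C\cap\Z^\rho$ with
\begin{equation}\label{eq:small}
 -\varepsilon|B|^{n-2}<F(B)<0.
\end{equation}
\end{theorem}

\medskip
\noindent\textbf{Outline of proof.}
Suppose that $\mu$ is irreducible and vanishes on an open piece of the
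nef boundary. A class just beyond this piece is not pseudoeffective.
We reach a contradiction by finding a line bundle there with a section.

\medskip
\noindent\emph{Rational independence gives a common ample neighborhood.}
A very general point $x$ of the piece satisfies no rational equation of
degree less than $n$. It therefore has positive degree on every proper
subvariety. All auxiliary classes near the ray of $x$, on either side of
the boundary, are then ample on one fixed hyperplane section.

\medskip
\noindent\emph{Riemann--Roch forces a gap in the values of $\mu$.}
For an auxiliary bundle $B$ close to the boundary, Kodaira vanishing
removes the cohomology in degrees at least two. The term $c(B)$ in the
Euler characteristic is positive and has order $|B|^{n-2}$. Hence a
large solution of \eqref{eq:small} for $F=\mu$ gives a section, provided
that $\varepsilon$ is small.

\medskip
\noindent\emph{A gap confines a continuous family to a countable set.}
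Cut the boundary by a rational three-dimensional subspace. After
rescaling along the resulting curve, $\mu(B)/|B|^{n-2}$ becomes an
indefinite ternary quadratic form on a moving lattice. If its values have
a gap, every limiting form is proportional to a rational one. We show
that a single rational form must serve along a whole arc. The arc then
lies on a rational conic, contrary to irreducibility. A flat piece of
the boundary is handled by Schmidt's approximation theorem.

\medskip
\noindent\textbf{Application.}
On a Calabi--Yau threefold with $\rho\geq3$ and no rational curve,
part~(2) gives a rational factorization $\mu=\ell q$. This replaces a
cubic equation by a quadratic one, for which five variables guarantee a
rational solution. Such a solution leads to an elliptic or K3 fibration
with a rational curve in a fibre.

\medskip
\noindent\textbf{Relations to earlier work.}
Li, Wang and Zheng study an irrational K\"ahler class through integral
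auxiliary classes. They exploit the rational independence of its
coordinates, and obtain one neighborhood in which all the auxiliary
classes are ample \cite[Section~3]{LWZ}. They then show that limiting
data which vary continuously in a countable set are constant
\cite[Section~4.2]{LWZ}. Sections~\ref{sec:aux} and~\ref{sec:small}
contain analogues of these two steps at the boundary of the cone. No theorem of
\cite{LWZ} is needed.

The use of Riemann--Roch and the positivity of $c_2$ near the
hypersurface $\mu=0$ is due to Wilson \cite{W89}. The bound of
\cite{HBW} is the best one known to us that involves only $\rho$.
Peternell \cite{Pet} and Oguiso \cite{Og} obtain a rational curve from a
nonzero effective divisor which is not ample. Diverio and Ferretti
\cite{DF} obtain one when $\rho\geq5$ and there is a nonzero nef divisor
which is not ample. Theorem~\ref{thm:main}(3) removes their second
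hypothesis. See \cite{LOP,LS} for further results starting from a nef
divisor. In higher dimensions, \cite{Kol,DFM} also start from a nef
divisor or a fibration.

Lattices adapted to a plane curve were used by Elkies \cite{El} and in
the work on rational points near manifolds \cite{BDV,Ber}. The lower
bounds in the latter papers reach the order of approximation in
\eqref{eq:small} with a sufficiently large constant. We need an
arbitrarily small constant and a prescribed sign. For this we use the
theory that grew from Margulis's proof of the Oppenheim conjecture
\cite{Mar}. The proof of Proposition~\ref{prop:curve} is an instance of
the linearization method of Dani and Margulis \cite{DM93}, and is close
to the work of Shah \cite{Sh} and Yang \cite{Yang} on expanding
translates of curves. Amerik and Verbitsky \cite{AV} applied the
Mozes--Shah theorem to hyperk\"ahler cones, where a rational quadratic
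form is given from the start.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} states the results that we quote.
Section~\ref{sec:aux} constructs the auxiliary neighborhood and proves
the gap. Section~\ref{sec:small} proves Theorem~\ref{thm:small}, and
Section~\ref{sec:curves} proves Theorem~\ref{thm:main}.

\medskip
\noindent\textbf{On the usage of AI.}
This paper was written by an AI model.

\section{Preliminaries}\label{sec:prelim}

After fixing notation, we state the inputs from algebraic geometry and
those concerning lattices.

\subsection{Notation and terminology}

\begin{description}[leftmargin=2.7cm,labelwidth=2.4cm,font=\normalfont,itemsep=0pt]
\item[$\Nef,\ \Amp$] The nef cone in $N_\R$ and its interior, the ample
cone. The nef cone contains no line.
\item[$H,\ S$] A very ample line bundle on $X$ and a smooth member
$S\in|H|$.
\item[$|\cdot|$] A fixed Euclidean norm, or Lebesgue measure for subsets
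of $\R$.
\item[$\mathcal L$] The space of unimodular lattices in $\R^3$.
\item[$Q_0$] The quadratic form $Q_0(v_0,v_1,v_2)=v_0v_2-\frac12v_1^2$.
\item[$\|Q\|$] The largest absolute value of a coefficient of a
quadratic form $Q$.
\end{description}
Cones are invariant under positive scalars. By Mahler's criterion, a
subset of $\mathcal L$ is relatively compact exactly when the lengths of
the nonzero vectors of its lattices have a positive lower bound.

\subsection{Positivity and contractions}

\begin{theorem}[Geometric inputs]\label{thm:geom}
Let $X$ satisfy \eqref{eq:setting}.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The polynomial $c$ is positive on $\Amp$ \cite{Yau}.
\item A real divisor class $y$ on a projective variety is ample if
$y^{\dim Z}\cdot Z>0$ for every irreducible subvariety $Z$ of positive
dimension \cite{CP}, \cite[Theorem~2.3.18]{Laz}.
\item A class $y\in\Nef$ is big if and only if $\mu(y)>0$
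\cite[Section~2.2]{Laz}.
\item If some effective $\Q$-divisor on $X$ is not nef, then $X$ has a
nontrivial birational contraction and contains a rational curve.
\item On a Calabi--Yau threefold, a nef divisor $D$ with $c(D)>0$ is
semiample \cite{Og,W94}. See also \cite[Section~2]{LOP}.
\end{enumerate}
\end{theorem}

Part~(d) is the cone theorem \cite[Theorem~3.7]{KoM} for the klt pair
$(X,t\Delta)$, where $\Delta$ is the given divisor and $t>0$ is small.
The contracted curves lie in $\Delta$, so the contraction is birational.

\subsection{Lattices and Diophantine approximation}

\begin{theorem}[Dani--Margulis, Mozes--Shah]\label{thm:orbits}
Consider the action of $\SO(Q_0)$ on $\mathcal L$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Every orbit is closed or dense. If the orbit of $L$ is closed,
then $Q_0|_L$ is a real multiple of an integral form.
\item If infinitely many distinct closed orbits meet one compact set,
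then their union is dense.
\end{enumerate}
\end{theorem}

Part~(a) is proved in \cite{DM89}. Part~(b) is a standard consequence of
\cite[Theorem~1.1 and Corollary~1.1]{MS}, obtained as follows. Choose a
component of each orbit meeting the compact set, and let $\nu_j$ be its
invariant probability measure. A subsequence converges to a homogeneous
probability measure $\nu$, and
$\operatorname{supp}\nu_j\subset g_j\operatorname{supp}\nu$ with
$g_j\to1$. The group $\SO(Q_0)^\circ$ is maximal among proper connected
subgroups of $\SL_3(\R)$, and it has finite index in its normalizer.
If $\operatorname{supp}\nu\neq\mathcal L$, it follows that $g_j$
normalizes $\SO(Q_0)^\circ$, and so belongs to it for large $j$.
The orbits would then not be distinct.

For an interval $I$, let $27I$ be the concentric interval of length
$27|I|$. The next statement is
\cite[Lemma~3.1, Proposition~3.4 and Theorem~5.2]{KlM} for analytic
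curves of three-dimensional lattices.

\begin{theorem}[Kleinbock--Margulis]\label{thm:KM}
Let $\mathcal F$ be a finite-dimensional space of real analytic
functions near $s_0\in\R$. There are an open interval $V\ni s_0$ and
constants $C,\alpha>0$ such that the following hold for every compact
interval $I$ with $27I\subset V$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $\varphi=\max_i|\varphi_i|$ for finitely many
$\varphi_i\in\mathcal F$, then for $\eta>0$,
\[
 \bigl|\{s\in I:\varphi(s)<\eta\sup\nolimits_I\varphi\}\bigr|
 \leq C\eta^\alpha|I|.
\]
\item Let $h:V\to\SL_3(\R)$ be such that the entries of $h$ and $h^{-1}$
belong to $\mathcal F$. Let $0<r\leq1/3$, and suppose that
\[
 \sup_{s\in I}|h(s)b|\geq r,\qquad
 \sup_{s\in I}|{}^th(s)^{-1}b|\geq r
 \qquad(b\in\Z^3\setminus\{0\}).
\]
For $0<\eta\leq r$, the set of $s\in I$ such that $h(s)\Z^3$ has a
nonzero vector shorter than $\eta$ has measure at most
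$C(\eta/r)^\alpha|I|$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Schmidt \cite{Sch}]\label{thm:Schmidt}
Let $G$ be a linear form on $\R^3$ whose coefficients are real algebraic
numbers, linearly independent over $\Q$. For every $\delta>0$ there is
$a>0$ such that $|G(b)|\geq a|b|^{-2-\delta}$ for all nonzero
$b\in\Z^3$.
\end{theorem}

\section{Auxiliary classes near the nef boundary}\label{sec:aux}

In this section we assume that $\mu$ is irreducible over $\Q$ and that
there is an open set $U\subset N_\R$ with
\begin{equation}\label{eq:round}
 U\cap\partial\Nef\neq\emptyset,\qquad
 \mu=0\ \text{ on }U\cap\partial\Nef.
\end{equation}
By Theorem~\ref{thm:geom}(c), this is the negation of the conclusion of
Theorem~\ref{thm:main}(1). We measure the position of a class relative
to the boundary by
\[
 \tau(y)\coloneqq\inf\{t\in\R:y+tH\in\Nef\}.
\]
This function is finite, convex and positively homogeneous of degree
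one. In particular it is continuous. The line $y+\R H$ meets
$\partial\Nef$ only at $y+\tau(y)H$, and $y+tH$ is ample for
$t>\tau(y)$.

\subsection{A common auxiliary neighborhood}

\begin{lemma}[A very general boundary class]\label{lem:generic}
There is $x\in U\cap\partial\Nef$ such that $c(x)>0$ and $x|_S$ is
ample. Moreover $d\mu_x(H)>0$.
\end{lemma}

\begin{proof}
The set $U\cap\partial\Nef$ projects onto a nonempty open subset of
$N_\R/\R H$. Let $P$ be a nonzero rational polynomial of degree less
than $n$. It is coprime to $\mu$ over $\Q$, and hence over $\C$.
The real algebraic set $\{\mu=P=0\}$ thus has dimension at most
$\rho-2$, and its image in $N_\R/\R H$ has measure zero. There are
countably many such $P$. We can therefore choose
$x\in U\cap\partial\Nef$ at which none of them vanishes.

Apply this to $c$ and to the polynomials $y\mapsto y^{\dim Z}\cdot Z$,
where $Z\subset X$ is an irreducible subvariety with $0<\dim Z<n$.
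Each is rational, has degree less than $n$, and is positive on $\Amp$.
Each is therefore positive at $x$. Theorem~\ref{thm:geom}(b) shows that
$x|_S$ is ample. Finally, $d\mu_x(H)=n\,x^{n-1}\cdot S>0$.
\end{proof}

\begin{lemma}[Uniform properties of nearby classes]\label{lem:nbhd}
There are an open cone $\mathcal C\ni x$ and constants $a,C>0$ such that
every $y\in\mathcal C$ has the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The restriction $y|_S$ is ample, and $c(y)\geq a|y|^{n-2}$.
\item If $\mu(y)<0$, then $y$ is not pseudoeffective and
\begin{equation}\label{eq:tau}
 0<\tau(y)\leq C\,|\mu(y)|\,|y|^{1-n}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity it suffices to treat $y$ in a small neighborhood of $x$.
Part~(i) then follows from Lemma~\ref{lem:generic} and the openness of
ampleness.

Choose a ball $U'\subset U$ centred at $x$ on which
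$d\mu(H)\geq b$ for some $b>0$. Since $\tau(x)=0$, both $y$ and
$z\coloneqq y+\tau(y)H$ lie in $U'$ when $y$ is close to $x$.
By \eqref{eq:round}, $\mu(z)=0$. The mean value theorem gives
\[
 -\mu(y)=\tau(y)\,d\mu_w(H)\qquad\text{for some }w\in U'.
\]
If $\mu(y)<0$, then $0<\tau(y)\leq|\mu(y)|/b$, which proves
\eqref{eq:tau}. If $y$ were also pseudoeffective, the nef class $z$
would be big. This contradicts $\mu(z)=0$.
\end{proof}

\subsection{Sections of the auxiliary bundles}

\begin{proposition}[The Riemann--Roch gap]\label{prop:gap}
Put $\varepsilon\coloneqq n(n-1)a/24$. Only finitely many
$B\in\mathcal C\cap N$ satisfy
\[
 -\varepsilon|B|^{n-2}<\mu(B)<0.
\]
\end{proposition}

\begin{proof}
Let $B$ satisfy this inequality, with $|B|$ large. We use the same
letter for a line bundle in its class.

\textit{Step 1. Remove the higher cohomology.}
By \eqref{eq:tau}, $\tau(B)\leq C\varepsilon/|B|<1$. Hence $B+H$ is
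ample on $X$. The bundle $B|_S$ is ample by Lemma~\ref{lem:nbhd}(i).
Consider the adjunction sequence
\[
 0\longrightarrow\mathcal O_X(K_X+B)
 \longrightarrow\mathcal O_X(K_X+B+H)
 \longrightarrow\mathcal O_S(K_S+B|_S)\longrightarrow0.
\]
By Kodaira vanishing, the last two sheaves have no higher cohomology.
Thus $H^i(X,K_X+B)=0$ for $i\geq2$, and
$h^0(X,K_X+B)\geq\chi(X,K_X+B)$.

\textit{Step 2. Compute the Euler characteristic.}
Since $c_1(X)$ vanishes in rational cohomology, Riemann--Roch gives
\begin{align*}
 \chi(X,K_X+B)
 &=\frac{\mu(B)}{n!}+\frac{c(B)}{12\,(n-2)!}+O(|B|^{n-3})\\
 &\geq\frac{a}{24\,(n-2)!}\,|B|^{n-2}+O(|B|^{n-3}).
\end{align*}
This is positive for large $|B|$. Then $K_X+B\equiv B$ is effective,
contrary to Lemma~\ref{lem:nbhd}(ii). Hence $|B|$ is bounded.
\end{proof}

\section{Limiting quadratic forms and small values}\label{sec:small}

This section is independent of $X$. We first prove a version of the
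Oppenheim theorem in which a plane curve takes the place of the conic.
Theorem~\ref{thm:small} then follows by taking a plane section.

\subsection{Values near a plane curve}

\begin{proposition}[Density of values near a curve]\label{prop:curve}
Let $\gamma$ be a real analytic map from an open interval to an open
cone $\mathcal C\subset\R^3\setminus\{0\}$, with
$\det(\gamma,\gamma',\gamma'')\neq0$ everywhere. Assume that no nonzero
rational quadratic form vanishes identically on $\gamma$. Let
$f:\mathcal C\to\R$ be smooth and positively homogeneous of degree two,
with $f=0$ and $df\neq0$ along $\gamma$. Then for every nonempty open
interval $J$ there are infinitely many $B\in\mathcal C\cap\Z^3$ with
$f(B)\in J$.
\end{proposition}

\begin{proof}
Suppose that there are only finitely many such $B$. After reversing the
parameter if necessary and multiplying $\gamma$ by a positive analytic
function, we have $\det(\gamma,\gamma',\gamma'')=1$. For $T\geq1$,
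define a matrix by its columns, and a lattice, by
\[
 g(s,T)\coloneqq\bigl(T\gamma(s),\ \gamma'(s),\ T^{-1}\gamma''(s)\bigr)
 \in\SL_3(\R),\qquad
 L(s,T)\coloneqq g(s,T)^{-1}\Z^3.
\]
The differential $df_{\gamma(s)}$ annihilates $\gamma(s)$ and
$\gamma'(s)$. Therefore
$\kappa(s)\coloneqq df_{\gamma(s)}(\gamma''(s))$ is nonzero.

Let $\mathcal F$ be spanned by $1$, the entries of $g(s,1)$, and their
pairwise products. For every $T$ it contains the entries of
$g(s,T)^{\pm1}$. It also contains the coefficients of
$Q\circ g(s,T)-Q_0$ for every quadratic form $Q$. Fix a parameter $s_0$,
and take $V,C,\alpha$ from Theorem~\ref{thm:KM}. Choose a compact
interval $I$ centred at $s_0$ and a nonempty bounded open interval $J_0$
such that
\[
 27I\subset V,\qquad \kappa(s)\overline{J_0}\subset J\quad(s\in I).
\]
Theorem~\ref{thm:KM} then applies to every compact subinterval of $I$,
with constants independent of $T$.

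\textit{Step 1. Pass the gap to the limiting lattices.}
Let $v=(v_0,v_1,v_2)$ range over a compact subset of $\{v_0>0\}$.
Taylor's formula gives, uniformly for $s\in I$,
\begin{equation}\label{eq:taylor}
 \frac{g(s,T)v}{Tv_0}
 =\gamma\Bigl(s+\frac{v_1}{Tv_0}\Bigr)
  +\frac{Q_0(v)}{(Tv_0)^2}\,\gamma''(s)+O(T^{-3}).
\end{equation}
For large $T$ this point lies in $\mathcal C$. Since $f$ vanishes on
$\gamma$ and has degree two,
\begin{equation}\label{eq:limitform}
 f\bigl(g(s,T)v\bigr)=\kappa(s)Q_0(v)+O(T^{-1}).
\end{equation}

Let $\mathcal O\subset\mathcal L$ consist of the lattices containing
three linearly independent vectors on which $Q_0$ takes values in $J_0$.
This set is open and $\SO(Q_0)$-invariant. It is also nonempty. Indeed,
for $0\neq e\in J_0$ and $t=2/(3e)$, the vectors
\[
 (1,0,e),\qquad(2,0,e/2),\qquad(1,t,e+t^2/2)
\]
have determinant one, and $Q_0=e$ on each of them.

We claim that
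\begin{equation}\label{eq:avoid}
 s_j\in I,\quad T_j\to\infty,\quad L(s_j,T_j)\to L
 \quad\Longrightarrow\quad L\notin\mathcal O.
\end{equation}
Otherwise, one of the three vectors in $L$ has $v_0\neq0$, and after a
change of sign $v_0>0$. Choose $v^{(j)}\in L(s_j,T_j)$ converging to it.
The vectors $B_j\coloneqq g(s_j,T_j)v^{(j)}$ are integral.
By \eqref{eq:taylor} they tend to infinity in $\mathcal C$, and by
\eqref{eq:limitform} they satisfy $f(B_j)\in J$ for large $j$.
This contradicts our assumption.

\textit{Step 2. Keep the lattices in a compact set.}
The last coordinate of $g(s,T)^{-1}b$ is $T\det(\gamma,\gamma',b)$, and
the first coordinate of ${}^tg(s,T)b$ is $T\langle\gamma,b\rangle$.
Neither vanishes identically on $I$ for a nonzero $b\in\R^3$.
For the second function this holds because $\gamma(I)$ spans $\R^3$.
If the first vanished, differentiation would give
$\det(\gamma,\gamma'',b)=0$, and so $b\in\R\gamma(s)$ for every $s$.
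Consequently both suprema over $I$ are at least a fixed positive
multiple of $T|b|$.

Apply Theorem~\ref{thm:KM}(b) to $h=g(\cdot,T)^{-1}$ with $r=1/3$.
It gives a compact set $K_0\subset\mathcal L$ and, for every large $T$,
a point $s_T\in I$ with $L(s_T,T)\in K_0$. Lattices in $K_0$ and their
duals have no nonzero vectors shorter than some fixed $r>0$.
We may therefore apply the same theorem on any subinterval containing
$s_T$. It gives a compact set $K_1\supset K_0$, independent of $T$,
such that
\begin{equation}\label{eq:return}
 \bigl|\{s\in I':L(s,T)\in K_1\}\bigr|\geq\tfrac23|I'|
 \qquad\text{for every compact interval }I'\text{ with }
 s_T\in I'\subset I.
\end{equation}

\textit{Step 3. Attach a rational form to each lattice in $K_1$.}
Let $\mathcal Z$ be the union of the $\SO(Q_0)$-orbits that meet
$K_1\setminus\mathcal O$. It is disjoint from $\mathcal O$.
By Theorem~\ref{thm:orbits}, it is a finite union of closed orbits. Put
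\[
 \mathcal D\coloneqq
 \{Q_0\circ g^{-1}:g\in\SL_3(\R),\ g^{-1}\Z^3\in\mathcal Z\}.
\]
This is a finite union of $\SL_3(\Z)$-orbits of real multiples of
nonzero integral forms. In particular, every bounded subset of
$\mathcal D$ is finite. For $Q\in\mathcal D$ write
\[
 \delta_Q(s,T)\coloneqq\|Q\circ g(s,T)-Q_0\|.
\]

Choose a compact set $\mathcal G\subset\SL_3(\R)$ such that every $g$
with $g^{-1}\Z^3\in K_1$ can be written as $g=\zeta g'$, with
$\zeta\in\SL_3(\Z)$ and $g'\in\mathcal G$. Only finitely many
$Q'\in\mathcal D$ satisfy $\|Q'\circ g'-Q_0\|\leq1$ for some
$g'\in\mathcal G$. Their pairwise differences stay bounded away from
zero after composition with elements of $\mathcal G$. Since
$\mathcal D$ is invariant under $\SL_3(\Z)$, there is $0<\delta_0<1$
with the following property: if $L(s,T)\in K_1$, then at most one
$Q\in\mathcal D$ satisfies $\delta_Q(s,T)\leq\delta_0$.

Now suppose that $T_j\to\infty$, $s_j\in I$ and $L(s_j,T_j)\in K_1$.
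Write $g(s_j,T_j)=\zeta_jg'_j$ and extract $g'_j\to g'_\infty$.
By \eqref{eq:avoid}, the lattice $(g'_\infty)^{-1}\Z^3$ belongs to
$\mathcal Z$. The forms
$Q_j\coloneqq Q_0\circ(\zeta_jg'_\infty)^{-1}$ therefore belong to
$\mathcal D$, and $\delta_{Q_j}(s_j,T_j)\to0$.

It follows that there are positive numbers $\eta(T)\to0$ such that, for
large $T$ and every $s\in I$ with $L(s,T)\in K_1$, some
$Q\in\mathcal D$ has $\delta_Q(s,T)<\eta(T)$. Once $\eta(T)<\delta_0$,
uniqueness gives, for every $Q\in\mathcal D$,
\begin{equation}\label{eq:improve}
 L(s,T)\in K_1,\quad\delta_Q(s,T)\leq\delta_0
 \quad\Longrightarrow\quad\delta_Q(s,T)<\eta(T).
\end{equation}

\textit{Step 4. One rational form serves along the whole arc.}
For large $T$, choose $Q_T\in\mathcal D$ with
$\delta_{Q_T}(s_T,T)<\eta(T)$. Let $I_T$ be the connected component of
$s_T$ in
\[
 \{s\in I:\delta_{Q_T}(s,T)\leq\delta_0\}.
\]
It is a compact interval of positive length. If $I_T\neq I$, continuity
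gives $\sup_{I_T}\delta_{Q_T}(\cdot,T)=\delta_0$. In that case
\eqref{eq:return}, \eqref{eq:improve} and Theorem~\ref{thm:KM}(a) yield
\[
 \tfrac23|I_T|
 \leq\bigl|\{s\in I_T:\delta_{Q_T}(s,T)<\eta(T)\}\bigr|
 \leq C\bigl(\eta(T)/\delta_0\bigr)^\alpha|I_T|.
\]
This is impossible for large $T$, so $I_T=I$. Reading off the
coefficients of $v_0^2$ and $v_1^2$, we obtain
\begin{equation}\label{eq:conic}
 \sup_I|Q_T(\gamma)|\leq T^{-2},\qquad\sup_I|Q_T(\gamma')|\leq2.
\end{equation}

The expression $\sup_I|Q(\gamma)|+\sup_I|Q(\gamma')|$ is a norm on
quadratic forms. Indeed, suppose that it vanishes. Differentiating
$Q(\gamma)=0$ twice shows that $\gamma(s)$ is $Q$-orthogonal to
$\gamma(s)$, $\gamma'(s)$ and $\gamma''(s)$. Thus the radical of $Q$
contains $\gamma(I)$, and $Q=0$.

By \eqref{eq:conic}, the forms $Q_T$ therefore lie in a finite subset of
$\mathcal D$. One form $Q$ occurs for arbitrarily large $T$, and
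\eqref{eq:conic} gives $Q(\gamma)=0$ on $I$. By analyticity this holds
on the whole curve. Since $Q$ is a multiple of a nonzero integral form,
this contradicts the hypothesis on $\gamma$.
\end{proof}

\subsection{Plane sections of an irreducible form}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
\textit{Step 1. Choose a factor and a plane.}
Over $\C$, the irreducible factors of $F$ are distinct and are Galois
conjugate up to scalars. Since $dF_x\neq0$, exactly one of them vanishes
at $x$. Call it $G$. Complex conjugation preserves this factor, so we
may take its coefficients to be real algebraic numbers. Write $F=GG_1$.
After shrinking $\mathcal C$ and choosing the sign of $G$, we have
$0\notin\mathcal C$ and $G_1>0$ on $\mathcal C$.

Consider the three-dimensional subspaces $W\subset\R^\rho$ containing a
point $y$ with
\begin{equation}\label{eq:plane}
 y\in\mathcal C,\qquad G(y)=0,\qquad dG_y|_W\neq0.
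\end{equation}
They form a nonempty open subset of the real Grassmannian. We can thus
choose $W$ to be rational and to lie in any prescribed nonempty Zariski
open subset of the complex Grassmannian. We identify $W\cap\Z^\rho$ with
$\Z^3$.

\textit{Step 2. The factor has degree at least two.}
By Bertini's theorem we may assume that $G|_W$ is irreducible over $\C$.
If $\deg G=2$, then $n\geq3$ implies that $G$ has a conjugate $G^\sigma$
not proportional to it. In this case we also require that $G|_W$ and
$G^\sigma|_W$ are not proportional.

Near $y$, the zero set of $G|_W$ is the cone over a real analytic arc in
$\mathbb P(W)$. The arc is not contained in a line. A subarc therefore
has a parametrization $\gamma$ in $\mathcal C\cap W$ with
$\det(\gamma,\gamma',\gamma'')\neq0$ and $dG_\gamma|_W\neq0$.
If a nonzero rational quadratic form $Q$ on $W$ vanished on $\gamma$,
it would be divisible by $G|_W$. Then $\deg G=2$, and both $G|_W$ and
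$G^\sigma|_W$ would be proportional to $Q$. Our choice of $W$ excludes
this. Proposition~\ref{prop:curve}, with $f(b)=F(b)/|b|^{n-2}$ and
$J=(-\varepsilon,0)$, gives \eqref{eq:small}.

\textit{Step 3. The factor is linear.}
If $G$ vanished on a nonzero rational vector, so would all its
conjugates, and $F$ would be invariant under translation by that vector.
Hence the three coefficients of $G|_W$ are linearly independent over
$\Q$. For large $T$, the volume of the convex body
\[
 \Pi_T\coloneqq\{b\in W:|b|\leq T,\ |G(b)|\leq T^{-2}\}
\]
is bounded below by a positive constant. Let
$\lambda_1\leq\lambda_2\leq\lambda_3$ be its successive minima.
Theorem~\ref{thm:Schmidt} with $\delta=1/10$ gives
\[
 a(\lambda_1T)^{-21/10}\leq\lambda_1T^{-2},
 \qquad\text{so}\qquad\lambda_1^{-1}=O(T^{1/30}).
\]
By Minkowski's second theorem $\lambda_1\lambda_2\lambda_3$ is bounded,
and hence $\lambda_3=O(T^{1/15})$. Every translate of $3\lambda_3\Pi_T$
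contains a lattice point.

Take $y$ as in \eqref{eq:plane} and $w\in W$ with $G(w)=1$. The
translate centred at $T^{5/4}y-T^{-7/4}w$ contains an integral point $B$
with
\[
 B=T^{5/4}y+O(T^{16/15}),\qquad G(B)=-T^{-7/4}+O(T^{-29/15}).
\]
For large $T$ we have $B\in\mathcal C$ and $F(B)<0$. Moreover
$|B|\to\infty$, and
\[
 \frac{|F(B)|}{|B|^{n-2}}=O\bigl(|G(B)|\,|B|\bigr)=O(T^{-1/2}).
\]
This proves \eqref{eq:small}.
\end{proof}

\section{Contractions and rational curves}\label{sec:curves}

The two preceding sections are incompatible with \eqref{eq:round}, which
proves the statements for irreducible intersection forms. We then treat
the reducible cubic forms.

\subsection{Irreducible intersection forms}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)--(2)]
If $\mu$ is invariant under translation by $u\in N_\Q$, then the
polynomial $\mu(H+tu)$ is constant in $t$. Thus
$u\cdot H^{n-1}=u^2\cdot H^{n-2}=0$, and the Hodge index theorem gives
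$u=0$. Hence $F=\mu$ satisfies the hypotheses of
Theorem~\ref{thm:small}.

If part~(1) failed, there would be an open set satisfying
\eqref{eq:round}. Take $x$ and $\mathcal C$ from
Lemmas~\ref{lem:generic} and~\ref{lem:nbhd}. Then $\mu(x)=0$ and
$d\mu_x\neq0$, so Theorem~\ref{thm:small} contradicts
Proposition~\ref{prop:gap}. This proves part~(1).

In particular, $\partial\Nef$ contains a big class. The big cone is
open, so it contains a rational class that is not nef.
Theorem~\ref{thm:geom}(d) proves part~(2).
\end{proof}

\subsection{Calabi--Yau threefolds}

The following lemma is contained in \cite{Pet,Og}. We recall how it
follows from semiampleness.

\begin{lemma}\label{lem:fibration}
Let $X$ be a Calabi--Yau threefold. If a rational nef class $D$
satisfies $\mu(D)=0$ and $c(D)>0$, then $X$ contains a rational curve.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:geom}(e), a multiple of $D$ defines a morphism
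$X\to Y$ with connected fibres, where $\dim Y$ is one or two.

If $\dim Y=1$, a general fibre is numerically a positive multiple of
$D$. It has trivial canonical bundle and positive Euler number, so it is
a projective K3 surface. It contains a rational curve by
\cite[Appendix]{MM}.

If $\dim Y=2$, take a general $\Sigma\in|kD|$ for $k$ large and
divisible. It is a smooth surface fibred over a curve, with general
fibre of genus one. Its Euler number is
\[
 c_2(X)\cdot\Sigma+\Sigma^3=k\,c(D)>0.
\]
Some fibre therefore has positive Euler number. By Kodaira's
classification, that fibre has a rational component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Suppose that $\rho\geq3$ and that $X$ contains no rational curve.

\textit{Step 1. Describe the ample cone.}
By Theorem~\ref{thm:geom}(d), every effective divisor is nef. Every big
class is therefore ample, and $\mu=0$ on $\partial\Nef$. Thus $\Amp$ is
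a connected component of $\{\mu\neq0\}$. By part~(2), $\mu=\ell q$ with
$\ell$ linear and $q$ quadratic, both rational. We choose their signs so
that both are positive on $\Amp$.

\textit{Step 2. The form $q$ is nondegenerate.}
Otherwise its radical contains a nonzero rational vector $u$. We have
seen that $\mu$ is not invariant under translation by $u$, so we may
normalize $\ell(u)=1$. Put $D\coloneqq H-\ell(H)u$. Then
\[
 \mu(D+tu)=t\,q(H).
\]
The ray $\{D+tu:t>0\}$ contains $H$ and avoids $\{\mu=0\}$, so it lies
in $\Amp$. It follows that $D$ and $u$ are nef. Both are rational, and
$\mu(D)=\mu(u)=0$. Since $c$ is linear and $c(H)>0$, one of $c(D)$ and
$c(u)$ is positive. This contradicts Lemma~\ref{lem:fibration}.

\textit{Step 3. The form $q$ has no rational zero.}
The ample cone is not a half-space, so there is $x\in\partial\Nef$ with
$\ell(x)>0$. Then $q(x)=0$, and in particular $q$ is indefinite. The
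quadric $\{q=0\}$ is smooth at $x$. In a suitable neighborhood of $x$,
its positive side is connected and meets $\Amp$, so it is contained in
$\Amp$. Thus $\partial\Nef$ contains an open piece of the quadric.
As $q$ has rank at least three, this piece does not lie in the
hyperplane $\{c=0\}$. After shrinking the piece, we have $c>0$ on it.

If $q$ had a nontrivial rational zero, projection from that zero would
show that rational points are dense in the real quadric. A rational
point of our piece would contradict Lemma~\ref{lem:fibration}.
Hence $q$ has no nontrivial rational zero. By Meyer's theorem
\cite[Chapter~IV, Section~3.2]{Se}, an indefinite rational quadratic
form in at least five variables has such a zero. Therefore $\rho\leq4$,
and $\mu$ has the stated form.
\end{proof}

\begin{remark}\label{rem:limits}
In the remaining case $\mu=\ell q$, the values of $q$ on $N$ are
discrete. Near a point of the quadric with $\ell>0$, the inequality
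\eqref{eq:small} then has no solutions for small $\varepsilon$.
For $\rho=2$ and irreducible $\mu$, solving \eqref{eq:small} for every
$\varepsilon$ would show that the slope of a boundary ray has unbounded
partial quotients. This is an open problem for algebraic numbers of
degree at least three. For $\rho=1$ the nef cone has no nonzero boundary
class.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AV} E.~Amerik and M.~Verbitsky, \emph{Morrison--Kawamata cone
conjecture for hyperk\"ahler manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er.
50 (2017), 973--993.
\bibitem{Ber} V.~Beresnevich, \emph{Rational points near manifolds and
metric Diophantine approximation}, Ann. of Math. 175 (2012), 187--235.
\bibitem{BDV} V.~Beresnevich, D.~Dickinson and S.~Velani,
\emph{Diophantine approximation on planar curves and the distribution of
rational points}, Ann. of Math. 166 (2007), 367--426.
\bibitem{CP} F.~Campana and T.~Peternell, \emph{Algebraicity of the
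ample cone of projective varieties}, J. Reine Angew. Math. 407 (1990),
160--166.
\bibitem{DM89} S.~G.~Dani and G.~A.~Margulis, \emph{Values of quadratic
forms at primitive integral points}, Invent. Math. 98 (1989), 405--424.
\bibitem{DM93} S.~G.~Dani and G.~A.~Margulis, \emph{Limit distributions
of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet
Math. 16 (1993), 91--137.
\bibitem{DF} S.~Diverio and A.~Ferretti, \emph{On a conjecture of Oguiso
about rational curves on Calabi--Yau threefolds}, Comment. Math. Helv.
89 (2014), 157--172.
\bibitem{DFM} S.~Diverio, C.~Fontanari and D.~Martinelli, \emph{Rational
curves on fibered Calabi--Yau manifolds}, Doc. Math. 24 (2019),
663--675.
\bibitem{El} N.~D.~Elkies, \emph{Rational points near curves and small
nonzero $|x^3-y^2|$ via lattice reduction}, Lecture Notes in Comput.
Sci. 1838, Springer, 2000, 33--63.
\bibitem{HBW} D.~R.~Heath-Brown and P.~M.~H.~Wilson, \emph{Calabi--Yau
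threefolds with $\rho>13$}, Math. Ann. 294 (1992), 49--57.
\bibitem{KlM} D.~Kleinbock and G.~A.~Margulis, \emph{Flows on
homogeneous spaces and Diophantine approximation on manifolds}, Ann. of
Math. 148 (1998), 339--360.
\bibitem{Kol} J.~Koll\'ar, \emph{Deformations of elliptic Calabi--Yau
manifolds}, in Recent Advances in Algebraic Geometry, Cambridge Univ.
Press, 2015, 254--290.
\bibitem{KoM} J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of
Algebraic Varieties}, Cambridge Univ. Press, 1998.
\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I},
Springer, 2004.
\bibitem{LOP} V.~Lazi\'c, K.~Oguiso and T.~Peternell, \emph{Nef line
bundles on Calabi--Yau threefolds, I}, Int. Math. Res. Not. (2020),
6070--6119.
\bibitem{LWZ} H.~Li, B.~Wang and K.~Zheng, \emph{Calabi flow in the
controlled K\"ahler cone}, arXiv preprint, November 2026.
\bibitem{LS} H.~Liu and R.~Svaldi, \emph{Rational curves and strictly
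nef divisors on Calabi--Yau threefolds}, Doc. Math. 27 (2022),
1581--1604.
\bibitem{Mar} G.~A.~Margulis, \emph{Formes quadratiques ind\'efinies et
flots unipotents sur les espaces homog\`enes}, C. R. Acad. Sci. Paris
S\'er. I 304 (1987), 249--253.
\bibitem{MM} S.~Mori and S.~Mukai, \emph{The uniruledness of the moduli
space of curves of genus 11}, Lecture Notes in Math. 1016, Springer,
1983, 334--353.
\bibitem{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic
invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15
(1995), 149--159.
\bibitem{Og} K.~Oguiso, \emph{On algebraic fiber space structures on a
Calabi--Yau 3-fold}, Internat. J. Math. 4 (1993), 439--465.
\bibitem{Pet} T.~Peternell, \emph{Calabi--Yau manifolds and a conjecture
of Kobayashi}, Math. Z. 207 (1991), 305--318.
\bibitem{Sch} W.~M.~Schmidt, \emph{Simultaneous approximation to
algebraic numbers by rationals}, Acta Math. 125 (1970), 189--201.
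\bibitem{Se} J.-P.~Serre, \emph{A Course in Arithmetic}, Springer, 1973.
\bibitem{Sh} N.~Shah, \emph{Equidistribution of expanding translates of
curves and Dirichlet's theorem on Diophantine approximation}, Invent.
Math. 177 (2009), 509--532.
\bibitem{W89} P.~M.~H.~Wilson, \emph{Calabi--Yau manifolds with large
Picard number}, Invent. Math. 98 (1989), 139--155.
\bibitem{W94} P.~M.~H.~Wilson, \emph{The existence of elliptic fibre
space structures on Calabi--Yau threefolds}, Math. Ann. 300 (1994),
693--703.
\bibitem{Yang} P.~Yang, \emph{Equidistribution of expanding translates
of curves and Diophantine approximation on matrices}, Invent. Math. 220
(2020), 909--948.
\bibitem{Yau} S.-T.~Yau, \emph{Calabi's conjecture and some new results
in algebraic geometry}, Proc. Nat. Acad. Sci. USA 74 (1977), 1798--1799.
\end{thebibliography}

\end{document}
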